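\documentclass[11pt,a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\hilb}{\mathscr{H}}
\newcommand{\Y}{\mathscr{Y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}

\title{Nelson-type Hamiltonians can be renormalised up to the threshold of collapse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the threshold up to which Hamiltonians of Nelson type can be renormalised by subtracting an energy. Let the boson dispersion grow like $|k|^\beta$, $0\leq\beta\leq2$, and let the self-energy diverge like $\Lambda^D$ with the cutoff. If $D<\beta$, the cutoff can be removed in the norm resolvent sense for every coupling. If $D>\beta$, no stable limit exists. On the line $D=\beta<2$ the limit exists at weak coupling and fails to exist at strong coupling. This line contains the Nelson model in four space dimensions and the acoustic polaron in two. The proof combines interior boundary conditions with a power counting for diagrams of arbitrary order.
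\end{abstract}

\section{Introduction}

Hamiltonians from quantum field theory are usually first defined with an ultraviolet cutoff. The simplest way to remove it is to subtract a divergent constant and to take the limit in Fock space. When this succeeds, it produces a semibounded self-adjoint operator whose spectrum and dynamics can be studied. It is therefore a basic problem to decide for which interactions it succeeds.

We consider this problem for a non-relativistic particle coupled linearly to a bosonic field in $d$ dimensions. At total momentum $P$ the Hamiltonian acts on the symmetric Fock space $\hilb=\Gamma(L^2(\R^d))$ and is formally
\begin{equation}\label{eq:formal}
 H(P)=\big(P-\dG(k)\big)^2+\dG(\omega)+a(v)+a^*(v).
\end{equation}
The standard examples obey power laws,
\begin{equation}\label{eq:power}
 \frac{\omega(k)}{|k|^\beta}\to1,\qquad \frac{v(k)^2}{|k|^{D+2-d}}\to g^2>0\qquad (|k|\to\infty),
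\end{equation}
with $0\leq\beta\leq2$. With a cutoff at $\Lambda$, the second-order energy diverges like $\Lambda^D$ if $D>0$ and like $\log\Lambda$ if $D=0$.

Two heuristic arguments restrict $D$. In perturbation theory, modes with momentum of size $K$ have the effective coupling $g^2K^{D-2}$, which suggests the condition $D<2$. On the other hand, a particle confined to a region of size $1/K$ has kinetic energy $K^2$, and it gains an energy of order $g^2K^{D+2-\beta}$ by deforming the field, as in the scaling argument of Emin and Holstein~\cite{EH}. This suggests a collapse for $D>\beta$.

For $D<0$ the interaction is a form perturbation, by the argument of Lieb and Yamazaki~\cite{LY}; see~\cite{DS} for the Dyson expansion in this setting. The case $d=3$, $\beta=1$, $D=0$ was renormalised by Nelson~\cite{Ne} and, at fixed momentum, by Cannon~\cite{Ca}; see also~\cite{GW}. Using the interior boundary conditions of Teufel and Tumulka~\cite{TT}, Lampart and Schmidt~\cite{LS,Sch} treated a class of models in $d\leq3$, which for $d=3$ requires $D<2\beta^2/(\beta^2+8)$. For $\beta=1$ this means $D<2/9$. Their representation of the operator underlies Lampart's proof that its resolvent improves positivity~\cite{La21}. By iterating the construction, Lampart reached $D=1$ for $\beta=2$~\cite{La19,La20}. He then covered all subcritical interactions, with strong resolvent convergence, provided that the dispersion relations of particle and field grow at the same rate~\cite{La23}. For~\eqref{eq:formal} this is the case $\beta=2$, in which the two heuristic conditions coincide. To our knowledge the threshold was not known for $0<\beta<2$, and in particular not for relativistic bosons.

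In this article we show that the threshold is $D=\beta$, in every dimension. We also treat the line $D=\beta<2$ itself, where the answer depends on the coupling constant. The algebraic scheme, in which the self-energy is absorbed into the free operator order by order, is that of~\cite{La19,La23}; a one-step version appears in~\cite[Sect.~3.1]{La21}. The new ingredients are an estimate for diagrams that uses the recoil of the particle at every vertex, and a weight that separates a few very energetic bosons from a macroscopically occupied field.

\section{Results}

\subsection{Notation and the cutoff Hamiltonians}

Throughout, $d\geq1$, and $\omega,v$ are real, even, measurable functions on $\R^d$ with $\omega>0$ almost everywhere and $v,\,\omega^{-1/2}v\in L^2_{\mathrm{loc}}$. A \emph{cutoff at $\Lambda$} is a real even function $\chi_\Lambda$ of bounded support, with $|\chi_\Lambda|\leq1$ and $\chi_\Lambda(k)=1$ for $|k|\leq\Lambda$. We put $v_\Lambda=\chi_\Lambda v$ and
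\begin{equation}
 p=P-\dG(k),\qquad M=1+\dG(\omega),\qquad L=p^2+M.
\end{equation}
The operator $H_\Lambda(P)=L-1+a(v_\Lambda)+a^*(v_\Lambda)$ is self-adjoint on $D(L)$. We use the letters $p,M,L$ also for variables $p\in\R^d$, $M\geq1$ and the function $p^2+M$. The pointwise annihilation operators satisfy the pull-through formula
\begin{equation}\label{eq:pull}
 a_kf(p,M)=f(p-k,M+\omega(k))\,a_k .
\end{equation}
We write $\mathscr{B}(X,Y)$ for the bounded operators from $X$ to $Y$, and $\varnothing$ for the vacuum.

\begin{definition}
The pair $(\omega,v)$ is \emph{renormalisable} if for every family of cutoffs there are numbers $E_\Lambda$ such that $H_\Lambda(P)-E_\Lambda$ is bounded from below, uniformly in $P$ and in large $\Lambda$, and converges as $\Lambda\to\infty$ to a self-adjoint operator $H(P)$ in the norm resolvent sense, uniformly in $P$.
\end{definition}

\subsection{Existence of the renormalised Hamiltonian}

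Our main result requires only one-sided bounds, and no regularity of $\omega$ or $v$.

\begin{thm}\label{thm:main}
For $d\geq1$ and $0\leq\beta<2$ there exists $g_0=g_0(d,\beta)>0$ with the following property. If, for some $c>0$ and all sufficiently large $|k|$,
\begin{equation}\label{eq:hyp}
 \omega(k)\geq c|k|^\beta,\qquad v(k)^2\leq c\,g_0^2\,|k|^{\beta+2-d},
\end{equation}
then $(\omega,v)$ is renormalisable. One can take for $E_\Lambda$ a polynomial functional of $v_\Lambda$ whose degree is bounded in terms of $\beta$, and with this choice $H(P)$ does not depend on the cutoff functions.
\end{thm}

The proof also describes the form domain of $H(P)$ by an interior boundary condition, see~\eqref{eq:ibc}.

\begin{rem}
The interaction survives in the limit. For large $\mu$ and almost every $k$,
\begin{equation*}
 a_k(H(P)+\mu)^{-1}\varnothing=-v(k)\big(H(P-k)+\omega(k)+\mu\big)^{-1}(H(P)+\mu)^{-1}\varnothing ,
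\end{equation*}
which is non-zero wherever $v$ is. Indeed, this identity holds with a cutoff by the commutation relations, and in each particle sector both sides converge in $L^2$ for $k$ in bounded sets.
\end{rem}

\subsection{Collapse and the threshold}

The converse is much simpler, and we prove it at once.

\begin{thm}\label{thm:collapse}
Assume~\eqref{eq:power} with $0\leq\beta\leq2$, and let $\chi_\Lambda=1(|k|\leq\Lambda)$. Suppose that $D>\beta$, or that $D=\beta<2$ and $|g|\geq g_1$ for a suitable $g_1=g_1(d,\beta)$. If $H_\Lambda(P)-E_\Lambda\geq1$ for all $P$ and $\Lambda$, then $(H_\Lambda(P)-E_\Lambda)^{-1}\to0$ strongly for every $P$. In particular, no subsequence has a self-adjoint limit in the strong resolvent sense.
\end{thm}

\begin{proof}
The direct integral of the $H_\Lambda(P)$ is unitarily equivalent~\cite{LLP} to
\[
 -\Delta_x+\dG(\omega)+a(e^{-ikx}v_\Lambda)+a^*(e^{-ikx}v_\Lambda).
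\]
We use Pekar's trial state. Let $f$ be a normalised Gaussian of width $1/\Lambda$, and $\hat\rho(k)=\int e^{-ikx}|f(x)|^2\ud x$. Take the product of $f$ with the coherent state of amplitude $-\hat\rho\,v/\omega$, restricted to $\Lambda/2\leq|k|\leq\Lambda$. For large $\Lambda$ this gives
\begin{equation*}
 E_\Lambda\leq\|\nabla f\|^2-\int_{\Lambda/2\leq|k|\leq\Lambda}\frac{v^2}{\omega}|\hat\rho|^2\,\ud k\leq C_1\Lambda^2-C_2\,g^2\Lambda^{D+2-\beta},
\end{equation*}
with $C_1,C_2>0$ depending only on $d,\beta,D$. In both cases of the theorem $-E_\Lambda$ therefore grows at least like $\Lambda^{D+2-\beta}$. We have $\|v_\Lambda\|=O(\Lambda^{(D+2)/2})$ and $D+2>2\beta$, so $(1+\|v_\Lambda\|)/|E_\Lambda|\to0$.

Fix $K$, and let $\Pi_K$ project onto the states without bosons in $|k|>K$. Then
\[
 \Pi_KH_\Lambda(P)=H_K(P)\Pi_K+\Pi_Ka(v_\Lambda-v_K),
\]
and the last operator has norm at most $\|v_\Lambda\|$. For large $\Lambda$ it follows that
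\begin{equation*}
 \big\|\Pi_K(H_\Lambda(P)-E_\Lambda)^{-1}\big\|\leq\frac{1+\|v_\Lambda\|}{\inf\sigma(H_K(P))-E_\Lambda}\to0 .
\end{equation*}
Taking adjoints proves the claim, since $\Pi_K\to1$ strongly as $K\to\infty$.
\end{proof}

\begin{cor}\label{cor}
Assume~\eqref{eq:power} with $0\leq\beta\leq2$.
\begin{enumerate}[label=\alph*)]
\item If $D<\beta$, then $(\omega,v)$ is renormalisable for every $g$.
\item If $D=\beta<2$, then $(\omega,v)$ is renormalisable for $|g|<g_0$, and is not for $|g|\geq g_1$.
\item If $D>\beta$, then $(\omega,v)$ is not renormalisable for any $g\neq0$.
\end{enumerate}
\end{cor}

For part a) with $\beta=2$, apply Theorem~\ref{thm:main} with an exponent $\beta'\in(\max\{D,0\},2)$. The other statements are immediate.

The Nelson model, $\omega=\sqrt{k^2+m^2}$ and $v=g\omega^{-1/2}$ with $m\geq0$, has $\beta=1$ and $D=d-3$. It thus exists without cutoff in $d=4$ at weak coupling, while it collapses in $d=4$ at strong coupling and in $d\geq5$ at every coupling. The acoustic polaron, $\omega=|k|$ and $v=g|k|^{1/2}$, has $D=d-1$ and behaves in the same way in $d=2$ and $d\geq3$, respectively.

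\begin{rem}
We do not treat the point $D=\beta=2$, nor the couplings $g_0\leq|g|<g_1$ in part b). Theorem~\ref{thm:collapse} does not exclude limits outside of Fock space, in the spirit of~\cite{FHV}, or limits that are not bounded from below.
\end{rem}

The plan for the proof of Theorem~\ref{thm:main} is as follows. Write $b=a(v_\Lambda)$. If $T$ solved the equation $T=\sigma-b(L+T)^{-1}b^*$ for some constant $\sigma$, then $L+b+b^*+\sigma$ would factor exactly as $(1-F)^*(L+T)(1-F)$ with $F=-(L+T)^{-1}b^*$. We solve this equation up to a high but finite order. The coefficients are sums of diagrams, which we estimate in Proposition~\ref{prop:diagrams}. Its proof rests on two observations. Every vertex changes the momentum of the particle, so the kinetic energy is large on at least one side of a vertex with large momentum. Moreover, this count is only sharp when the boson momenta satisfy linear constraints, which cost volume.

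\section{Proof of renormalisability}

The dilation $k\mapsto c^{1/(2-\beta)}k$ reduces~\eqref{eq:hyp} to the case $c=1$. Choose $K_0\geq1$ such that~\eqref{eq:hyp} holds for $|k|\geq K_0$. Until the last step of the proof we replace $v$ by $v\,1(|k|\geq K_0)$. Hence
\begin{equation}\label{eq:v}
 v(k)=0\ \text{ for }|k|<K_0,\qquad |v(k)|\leq g|k|^{(\beta+2-d)/2},
\end{equation}
where $g=g_0\leq1$ will be chosen small. We fix
\[
 \eta=(2-\beta)/128,\qquad n_0=\lceil1/\eta\rceil .
\]
We write $A\lesssim B$ if $A\leq CB$ with a constant that depends only on $d$, $\beta$ and the size of the diagrams involved, and $A\asymp B$ if also $B\lesssim A$. All diagrams that we use have a size bounded in terms of $\beta$. Constants never depend on $P$, $g$, $K_0$ or the cutoff.

\subsection{Weights and diagrams}

Set
\begin{equation}
 J=M^{3/4}L^{1/4},\qquad Y=(L/J)^{1/2}=(L/M)^{3/8}\geq1 .
\end{equation}
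For $K\in K_02^{\N_0}$ let $\cN_K$ be the number of bosons with $K\leq|k|<2K$, and define the multiplication operator $W\geq1$ by
\begin{equation}
 W^2=1+\sup_K\min\big\{K^\beta\cN_K,\ \cN_K^{2/(2-\beta)}\big\}.
\end{equation}
Since $\omega(k)\geq|k|^\beta$ on these shells, the definition gives
\begin{equation}\label{eq:W}
 W^2\leq M\leq J\leq L,\qquad K^\beta\cN_K\leq M,\qquad K^\beta(\cN_K+1)\lesssim W^{2-\beta}(W+K)^\beta .
\end{equation}
Adding one boson, of any momentum, changes $W$ by at most a constant factor. We call an operator \emph{local} if it changes $W$ by at most a constant factor. Finite sums of products of boundedly many creation, annihilation and multiplication operators are local. A decomposition into dyadic values of $W$ shows that
\begin{equation}\label{eq:local}
 \|W^tAW^{-t}\|\lesssim\|A\|\qquad\text{for local $A$ and $|t|\leq3$.}
\end{equation}

A \emph{diagram} $\Gamma$ has vertices $1,\dots,N$, listed in the order in which they act. Each vertex is a creation or an annihilation. Some creations are paired with later annihilations, and each pair forms an \emph{internal line}. Every unpaired creation carries an \emph{outgoing} line, and every unpaired annihilation an \emph{incoming} line. A \emph{block} is a non-empty set of consecutive vertices. It is \emph{closed} if it is a union of internal lines. We require:
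\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} Among the first $i$ vertices there are more creations than annihilations if $0<i<N$, and equally many if $i=N$.
\item\label{D2} No block other than $\{1,\dots,N\}$ is closed.
\end{enumerate}
The diagram is called closed if $\{1,\dots,N\}$ is closed, and \emph{open} otherwise. By~\ref{D1}, an open diagram has both incoming and outgoing lines.

The \emph{interval} $i\in\{0,\dots,N\}$ lies after vertex $i$ and before vertex $i+1$. It is \emph{interior} if $0<i<N$. An internal line \emph{covers} the intervals between its two vertices, an outgoing line those after its vertex, and an incoming line those before its vertex. Given a momentum $k_\ell$ for each line $\ell$, put
\begin{equation}
 p_i=p-\sum_{\ell\text{ covers }i}k_\ell,\qquad M_i=M+\sum_{\ell\text{ covers }i}\omega(k_\ell).
\end{equation}
Let $L_i,J_i,Y_i$ be the values of $L,J,Y$ at $(p_i,M_i)$, and $J_*=\min_{0<i<N}J_i$. Given form factors $v_1,\dots,v_N$ and functions $G_i(p,M)$, called propagators, we define
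\begin{equation}\label{eq:V}
 V_\Gamma=\int\prod_{\ell\ \out}a^*_{k_\ell}\ \prod_{i=1}^Nv_i(k_{\ell(i)})\prod_{i=1}^{N-1}G_i(p_i,M_i)\ \prod_{\ell\ \inn}a_{k_\ell}\ \prod_\ell\ud k_\ell ,
\end{equation}
where $\ell(i)$ is the line at vertex $i$. For closed $\Gamma$ this is a function of $(p,M)$. The following bounds are proved in Appendix~\ref{app}.

\begin{prop}\label{prop:diagrams}
Let $v_1,\dots,v_N$ satisfy~\eqref{eq:v} and have bounded support. Put $\Pi=\prod_{i=1}^{N-1}L_i|G_i(p_i,M_i)|$, and let $\theta\geq0$.
\begin{enumerate}[label=\alph*)]
\item\label{Pa} If $\Gamma$ is open and $\Pi\leq1$, then $|\langle\phi,V_\Gamma\psi\rangle|\lesssim g^N\|L^{1/2}\phi\|\|L^{1/2}\psi\|$.
\item\label{Pb} If $\Pi\leq J_*^{-1}$, then $|\langle\phi,V_\Gamma\psi\rangle|\lesssim g^N\|Y\phi\|\|Y\psi\|$.
\item\label{Pc} If $\Pi\leq J_*^{-\theta}$ and $\theta+N\eta\geq1$, then $|\langle\phi,V_\Gamma\psi\rangle|\lesssim g^N\|WY\phi\|\|WY\psi\|$.
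\item\label{Pd} If $\Gamma$ is closed and $\Pi\leq J_*^{-1}M^{-\theta}$, then $|V_\Gamma(p,M)|\lesssim g^NY^2M^{-\theta-N\eta}$.
\end{enumerate}
If one of the $v_i$ vanishes for $|k|\leq\Lambda$, then $\psi$ may be replaced by $(W/\Lambda)^{2\eta}\psi$ on the right of \ref{Pa}--\ref{Pc}, and the right side of~\ref{Pd} may be multiplied by $\Lambda^{-2\eta}$.
\end{prop}

\subsection{The self-energy}

Let $b=a(v_\Lambda)$. We construct numbers $\sigma_n$, functions $\tau_n(p,M)$ and operators $T_n$ by recursion on $n\geq1$. We say that $V_\Gamma$ has \emph{order $n$} if all its form factors equal $v_\Lambda$, its propagators are of the form
\begin{equation}\label{eq:G}
 L^{-1}\tau_{m_1}L^{-1}\cdots\tau_{m_r}L^{-1},\qquad r\geq0,
\end{equation}
and $N/2$ plus the sum of all the indices $m$, over all propagators, equals $n$. The recursion will ensure that
\begin{equation}\label{eq:Tform}
 T_n=\tau_n(p,M)+\text{a finite sum of terms $\pm V_\Gamma$, open and of order $n$}.
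\end{equation}

\begin{lem}\label{lem:wick}
If $T_{n_1},\dots,T_{n_j}$, $j\geq0$, have the form~\eqref{eq:Tform}, then
\begin{equation}\label{eq:product}
 bL^{-1}T_{n_1}L^{-1}\cdots T_{n_j}L^{-1}b^*
\end{equation}
is a finite sum of terms $\pm V_\Gamma$ of order $1+n_1+\dots+n_j$.
\end{lem}

\begin{proof}
Insert~\eqref{eq:Tform}, merge the $\tau$'s with the adjacent factors $L^{-1}$, and normal order using~\eqref{eq:pull}. The result is the sum over all ways of joining outgoing lines of earlier factors to incoming lines of later ones. Each term has the form~\eqref{eq:V} and satisfies~\ref{D1}.

To check~\ref{D2}, let $B$ be a minimal closed block. Count creations minus annihilations, starting at the first vertex of $B$. This count is never negative within $B$, and by minimality it first returns to zero at the last vertex of $B$. If $B$ starts at vertex $1$, it is therefore the whole diagram. Otherwise $B$ starts within one of the inserted open diagrams, and it ends within the same one by~\ref{D1} for that diagram. New lines only join different factors, so $B$ would be a closed block of an open diagram. This is impossible.
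\end{proof}

Given $T_1,\dots,T_{n-1}$, define
\begin{equation}\label{eq:B}
 B_n=\sum_{j\geq0}(-1)^j\sum_{n_1+\dots+n_j=n-1}bL^{-1}T_{n_1}L^{-1}\cdots T_{n_j}L^{-1}b^*,
\end{equation}
so that $B_1=bL^{-1}b^*$. Let $q_n(p,M)$ be the contribution of the closed diagrams to $B_n$, and set
\begin{equation}
 \sigma_n=q_n(0,1),\qquad \tau_n=\sigma_n-q_n,\qquad T_n=\sigma_n-B_n .
\end{equation}
Then~\eqref{eq:Tform} holds. The number $\sigma_n$ is a homogeneous polynomial of degree $2n$ in $v_\Lambda$. The function $\tau_n$ is even in $p$, because $v_\Lambda$ and $\omega$ are even. The operator $T_n$ is symmetric, and it is bounded as long as there is a cutoff.

Given two cutoffs that both equal one for $|k|\leq\Lambda$, we write $\delta A$ for the difference of the two versions of an object $A$.

\begin{lem}\label{lem:tau}
Let $n\leq n_0$ and $\theta_n=\min\{n\eta,1\}$. For $2j+|\alpha|\leq2$,
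\begin{equation}\label{eq:tau}
 |\tau_n|\lesssim g^{2n}LJ^{-\theta_n},\qquad |\partial_M^j\partial_p^\alpha\tau_n|\lesssim g^{2n}LJ^{-j-|\alpha|/2}M^{-\theta_n}.
\end{equation}
The same bounds hold for $\delta\tau_n$, with an additional factor $\Lambda^{-2\eta}$.
\end{lem}

\begin{proof}
We use induction on $n$ and suppress the powers of $g$. Consider a closed diagram of order $n$, and let $\theta$ be the sum of $\theta_m$ over all the functions $\tau_m$ in its propagators. Since $N\geq2$, we have $\theta+N\eta\geq\theta_n+\eta$. Differentiate under the integral, with $2j+|\alpha|=2$. By the induction hypothesis and the product rule, each resulting term has $\Pi\lesssim J_*^{-1}M^{-\theta}$. Proposition~\ref{prop:diagrams}\ref{Pd} yields
\begin{equation}\label{eq:second}
 |\partial_M\tau_n|+|\nabla_p^2\tau_n|\lesssim(L/M)^{3/4}M^{-\theta_n-\eta}.
\end{equation}
This implies the second bound in~\eqref{eq:tau} for $2j+|\alpha|=2$.

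Now integrate~\eqref{eq:second} along the segments $(0,1)\to(0,L)\to(p,L)\to(p,M)$, where $L=p^2+M$. As $\tau_n(0,1)=0$ and $\nabla_p\tau_n(0,L)=0$, we find
\begin{equation*}
 |\tau_n(p,M)|\lesssim\int_1^Ls^{-\theta_n-\eta}\ud s+p^2L^{-\theta_n}+\int_M^L(L/s)^{3/4}s^{-\theta_n-\eta}\ud s .
\end{equation*}
The first two terms are $\lesssim L^{1-\theta_n}\leq LJ^{-\theta_n}$. In the third we use that
\[
 L^{3/4}s^{1/4-\theta_n}\leq L^{1-\theta_n/4}M^{-3\theta_n/4}=LJ^{-\theta_n}\qquad(M\leq s\leq L)
\]
and that $s^{-1-\eta}$ is integrable. This proves the first bound, and hence the second one for $j=|\alpha|=0$. The case $|\alpha|=1$ follows from Taylor's formula on the ball of radius $J^{1/2}/2$ around $p$, on which $L$ and $J$ vary by bounded factors.

For $\delta\tau_n$, write the difference of two diagrams as a telescoping sum. Each term contains either a form factor $\delta v_\Lambda$, which vanishes for $|k|\leq\Lambda$, or a function $\delta\tau_m$ with $m<n$. Thus~\eqref{eq:second} gains the factor $\Lambda^{-2\eta}$, and the rest of the argument is unchanged.
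\end{proof}

Consider a diagram of order $n$ that only involves $\tau_1,\dots,\tau_{n_0}$. By Lemma~\ref{lem:tau} it satisfies
\begin{equation}\label{eq:order}
 \Pi\lesssim J_*^{-\theta}\qquad\text{for some $\theta\geq0$ with}\quad\theta+N\eta\geq\min\{n\eta,1\}.
\end{equation}
So Proposition~\ref{prop:diagrams}\ref{Pa} applies to it if it is open, and Proposition~\ref{prop:diagrams}\ref{Pc} applies if $n\geq n_0$.

\subsection{A modified representation of the Hamiltonian}

Let $\hilb_t$ and $\Y_t$ be the spaces with norms $\|W^t\psi\|$ and $\|W^tY\psi\|$. Then $\Y_0\subset\hilb$, and by~\eqref{eq:W}
\begin{equation}\label{eq:embed}
 \|L^{-1/2}\|_{\mathscr{B}(\hilb_t,\Y_{t+1})}\leq1 .
\end{equation}
Put $T=\sum_{n\leq n_0}T_n$, $\sigma=\sum_{n\leq n_0}\sigma_n$ and $\widehat T=L^{-1/2}TL^{-1/2}$. We will see that $\|\widehat T\|\leq1/2$ for small $g$, so we may define
\begin{equation}
 F=-(L+T)^{-1}b^*,\qquad S=\sigma-T-b(L+T)^{-1}b^* .
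\end{equation}
Expanding the product shows that, as forms on $D(L^{1/2})$,
\begin{equation}\label{eq:rep}
 H_\Lambda(P)+\sigma+1=(1-F)^*(L+T)(1-F)+S .
\end{equation}

\begin{prop}\label{prop:rep}
If $g$ is sufficiently small, depending only on $d$ and $\beta$, then:
\begin{enumerate}[label=\alph*)]
\item\label{Ra} $\|\widehat T\|_{\mathscr{B}(\hilb_t)}\lesssim g^2$ for $t=-1,0,1$, and $\|\delta\widehat T\|_{\mathscr{B}(\hilb_t,\hilb_{t-1})}\lesssim\Lambda^{-\eta}$ for $t=0,1$;
\item\label{Rb} $\|F\|_{\mathscr{B}(\Y_t)}\lesssim g$ for $t=0,1,2$, and $\|\delta F\|_{\mathscr{B}(\Y_t,\Y_{t-1})}\lesssim\Lambda^{-\eta}$ for $t=1,2$;
\item\label{Rc} $|\langle\phi,S\psi\rangle|\lesssim g^2\|\phi\|_{\Y_{1-t}}\|\psi\|_{\Y_{1+t}}$ for $t=-1,0,1$, and $|\langle\phi,\delta S\,\psi\rangle|\lesssim\Lambda^{-\eta}\|\phi\|_{\Y_1}\|\psi\|_{\Y_2}$.
\end{enumerate}
\end{prop}

\begin{proof}
Differences of diagrams are always treated by telescoping, as in Lemma~\ref{lem:tau}. They gain a factor $(W/\Lambda)^{2\eta}$. For local operators it suffices to prove each bound for one value of $t$, by~\eqref{eq:local}.

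Part~\ref{Ra} follows from~\eqref{eq:Tform}, Lemma~\ref{lem:tau} and Proposition~\ref{prop:diagrams}\ref{Pa}. For small $g$, the Neumann series then shows that $\Delta=(1+\widehat T)^{-1}$ is bounded on $\hilb_t$ for $t=-1,0,1$. By the resolvent identity, $\delta\Delta$ obeys the same bounds as $\delta\widehat T$.

Define the local operators
\[
 F_j=L^{-1}(-TL^{-1})^jb^*,\qquad A=L^{-1/2}(-TL^{-1})^{n_0}b^* .
\]
Expanding $(L+T)^{-1}=L^{-1/2}\Delta L^{-1/2}$ gives
\begin{align}
 F&=-\sum_{j<n_0}F_j-L^{-1/2}\Delta A,\label{eq:Fexp}\\
 b(L+T)^{-1}b^*&=\sum_{j<2n_0}bL^{-1}(-TL^{-1})^jb^*+A^*\Delta A .\label{eq:Sexp}
\end{align}

The operator $F_j^*Y^2F_j$ is a sum of products~\eqref{eq:product} in which one factor $L^{-1}$ is replaced by $L^{-1}Y^2L^{-1}=L^{-1}J^{-1}$. Its diagrams have $\Pi\lesssim J_*^{-1}$, so Proposition~\ref{prop:diagrams}\ref{Pb} gives $\|F_j\|_{\mathscr{B}(\Y_t)}\lesssim g$. The operator $A^*A$ is a sum of products~\eqref{eq:product} of order greater than $n_0$. By~\eqref{eq:order} and Proposition~\ref{prop:diagrams}\ref{Pc}, $\|A\|_{\mathscr{B}(\Y_{t+1},\hilb_t)}\lesssim g$.

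The proof of Lemma~\ref{lem:wick} also applies when the vertices carry different form factors. We can therefore treat $(\delta F_j)^*Y^2\delta F_j$ and $(\delta A)^*\delta A$ in the same way, and obtain
\[
 \|\delta F_j\|_{\mathscr{B}(\Y_t,\Y_{t-1})}+\|\delta A\|_{\mathscr{B}(\Y_{t+1},\hilb_{t-1})}\lesssim\Lambda^{-\eta}.
\]
Now~\ref{Rb} follows from~\eqref{eq:Fexp} and~\eqref{eq:embed}.

By~\eqref{eq:B}, the terms of order at most $n_0$ in the sum in~\eqref{eq:Sexp} add up to $\sum_{n\leq n_0}B_n=\sigma-T$. Hence $-S$ equals $A^*\Delta A$ plus finitely many diagrams of order greater than $n_0$. The bounds on $A$ and $\Delta$, together with Proposition~\ref{prop:diagrams}\ref{Pc}, give~\ref{Rc}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We choose $E_\Lambda=-\sigma$. For small $g$, the operator $U=(1-F)^{-1}$ is bounded on $\Y_0$, $\Y_1$ and $\Y_2$, and $\delta U$ obeys the same bounds as $\delta F$. Set
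\[
 \Xi=UL^{-1/2},\qquad X=1+\widehat T+\Xi^*S\,\Xi .
\]
By~\eqref{eq:embed} and Proposition~\ref{prop:rep},
\begin{equation}\label{eq:Xbounds}
 \|\Xi W\|\lesssim1,\qquad\|X-1\|_{\mathscr{B}(\hilb_t)}\lesssim g^2\ \ (t=0,1),\qquad\|\delta\Xi\|+\|\delta X\,W^{-1}\|\lesssim\Lambda^{-\eta}.
\end{equation}
We fix $g=g_0$ so small that $\|X-1\|_{\mathscr{B}(\hilb_t)}\leq1/2$ for $t=0,1$, in addition to the previous conditions.

In the presence of a cutoff, $F$ maps $\hilb$ into $D(L^{1/2})$. As $U=1+FU$, the operator $\Xi$ is then a bijection from $\hilb$ onto $D(L^{1/2})$. By~\eqref{eq:rep}, the form of $H_\Lambda(P)-E_\Lambda+1$ takes the value $\langle\phi,X\phi\rangle$ at $\Xi\phi$. This operator is thus strictly positive, with inverse
\begin{equation}\label{eq:R}
 R=\Xi X^{-1}\Xi^* .
\end{equation}
We estimate $\delta R$ by varying one factor at a time. The outer factors contribute $O(\Lambda^{-\eta})$ by~\eqref{eq:Xbounds}. Marking objects for the second cutoff by a prime, the middle factor contributes a term of the form
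\[
 \Xi X^{-1}\,(\delta X\,W^{-1})\,(WX'^{-1}W^{-1})\,(\Xi'W)^*,
\]
which is $O(\Lambda^{-\eta})$ as well. So $\|\delta R\|\lesssim\Lambda^{-\eta}$, uniformly in $P$. Hence $R$ converges in norm, and the limit does not depend on the cutoff functions.

It remains to see that the limit is a resolvent. The operators $\widehat T$, $F$, $S$ converge in the norms in which we estimated their differences. By density, their limits inherit the other bounds of Proposition~\ref{prop:rep}. The limit of $R$ is therefore given by~\eqref{eq:R}, with $\Xi$ and $X$ built from these limits. The range of $\Xi$ is dense in $\hilb$, because $D(L^{1/2})$ is dense in $\Y_1$ and $U$ is an isomorphism of $\Y_1$. Since $X^{-1}\geq2/3$, the operator $R$ is positive and injective. It is thus the inverse of $H(P)+1$ for a self-adjoint operator $H(P)\geq-1$, whose form domain is
\begin{equation}\label{eq:ibc}
 \operatorname{ran}\Xi=\big\{\psi\in\Y_1:(1-F)\psi\in D(L^{1/2})\big\}.
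\end{equation}

Finally, we restore the part $v_0=v\,1(|k|<K_0)$ of the original form factor. Let $\Phi=a(v_0)+a^*(v_0)$ and $\Omega=\dG(\omega1(|k|<K_0))$. The operator $H_\Lambda(P)$ without $v_0$ commutes with $\Omega$. For fixed momenta $k_1,\dots,k_j$ of the bosons with $|k|<K_0$, the difference $H_\Lambda(P)-\Omega$ acts as a restriction of $H_\Lambda(P-k_1-\dots-k_j)$. It follows that $\Omega\leq H_\Lambda(P)-E_\Lambda+1$.

For $\mu\geq1$, the resolvent $R_\mu=(H_\Lambda(P)-E_\Lambda+1+\mu)^{-1}$ thus satisfies $\|(\Omega+1)R_\mu\|\leq1$, and so does its limit. We also have $\|\Phi\psi\|\leq C(v_0)\|(\Omega+1)^{1/2}\psi\|$. Therefore
\[
 \|\Phi R_\mu\|\leq C(v_0)\mu^{-1/2},\qquad\|\Phi\,\delta R_\mu\|\leq C(v_0)\big(2\|\delta R_\mu\|\big)^{1/2}.
\]
For large $\mu$, the Kato--Rellich theorem shows that adding $\Phi$ preserves self-adjointness, the form domain and the existence of a uniform lower bound. The new resolvents $R_\mu(1+\Phi R_\mu)^{-1}$ converge in norm, uniformly in $P$. This completes the proof. \qed

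\appendix
\section{Technical Lemmas}\label{app}

We prove Proposition~\ref{prop:diagrams} by counting energy denominators scale by scale, in the tradition of Weinberg and Hepp~\cite{We,He}, and then applying a Schur test.

Fix a diagram and a point $(p,M)$. A \emph{cell} is the set of line momenta defined by conditions
\[
 K_\ell\leq|k_\ell|<2K_\ell,\qquad y_\ell\leq M+\omega(k_\ell)<2y_\ell,\qquad 2^{j_i}M\leq L_i<2^{j_i+1}M
\]
for all lines $\ell$ and all $0\leq i\leq N$, where $K_\ell\in K_02^{\N_0}$, $y_\ell\in M2^{\N_0}$ and $j_i\in\N_0$. Put $x_\ell=y_\ell+K_\ell^2$. For a vertex $i$ we write $K_i,x_i,y_i$ for the values on its line. The functions $M_i,L_i,J_i,Y_i$ are constant on a cell up to bounded factors, and we evaluate them at any point of it.

Let $m_\out$ be the supremum, over the incoming momenta, of the measure of the set of internal and outgoing momenta for which the configuration lies in the cell. Define $m_\inn$ in the same way with incoming and outgoing lines exchanged.

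\begin{lem}\label{lem:count}
On every non-empty cell,
\begin{equation}\label{eq:count}
 \frac{(m_\inn m_\out)^{1/2}}{Y_0Y_N\prod_{i=1}^{N-1}L_i}\lesssim Z\prod_{i=1}^N\frac{K_i^{d/2}}{(x_iy_i)^{1/2}}\Big(\frac{y_i}{x_i}\Big)^{1/16}
\end{equation}
with $Z=\min\{J_*,x_1,\dots,x_N\}$. If the diagram is open, this also holds with $Z=(J_0J_N)^{1/2}$.
\end{lem}

\begin{proof}
We use the formula $\log a=\int_1^\infty1(a>\lambda)\,\ud\lambda/\lambda$ for $a\geq1$. Fix a level $\lambda\geq1$. Call the interval $i$ \emph{hot} if $L_i>\lambda$, and \emph{cold} otherwise. Call a line, and its vertices, \emph{heavy} if $y_\ell>\lambda$, \emph{fast} if $y_\ell\leq\lambda<x_\ell$, and \emph{slow} otherwise.

\emph{Step 1: Volumes.} Let $r_\out(\lambda)$ be the rank of the family $\{p_i:i\text{ cold}\}$, viewed as linear forms in those internal and outgoing momenta for which $K_\ell^2>\lambda$. Define $r_\inn(\lambda)$ similarly. Then
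\begin{equation}\label{eq:vol}
 m_\out\lesssim\exp\Big(-\frac d2\int_1^\infty r_\out\,\frac{\ud\lambda}{\lambda}\Big)\prod_{\ell\text{ internal or outgoing}}K_\ell^d ,
\end{equation}
and likewise for $m_\inn$. To see this, regard the $k_\ell$ and $p_i$ as affine forms in the integration variables, and assign to them the sizes $K_\ell$ and $L_i^{1/2}$. Go through the forms in order of increasing size, keeping each one whose linear part is independent of those kept before. This yields a basis with integer coefficients, so $m_\out$ is bounded by a constant times the product of the $d$-th powers of its sizes. The number of basis elements of size greater than $\lambda^{1/2}$ is the number of variables with $K_\ell^2>\lambda$, minus $r_\out(\lambda)$. This gives~\eqref{eq:vol}.

\emph{Step 2: Reduction to a count.} Let $I$ be the number of hot interior intervals, and let $h$ and $f$ be the numbers of heavy and fast vertices. Put
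\[
 b_i=\tfrac38\,1(M_i\leq\lambda<L_i),\qquad z_i=\tfrac34\,1(M_i>\lambda)+\tfrac14\,1(L_i>\lambda).
\]
These integrate to $\log Y_i$ and $\log J_i$. For the first choice of $Z$, let $z$ be the minimum of the numbers $z_i$, $0<i<N$, and $1(x_i>\lambda)$, $1\leq i\leq N$. For the second choice, let $z=(z_0+z_N)/2$. In both cases $\int z\,\ud\lambda/\lambda\leq\log Z$. By~\eqref{eq:vol} and $d\geq1$, it suffices to prove
\begin{equation}\label{eq:level}
 I+b_0+b_N+z+\tfrac14(r_\inn+r_\out)\geq h+\tfrac12f+\tfrac1{16}f .
\end{equation}
All terms here are bounded, so we may omit a set of levels of bounded measure for $\ud\lambda/\lambda$. We thus assume that $\lambda$ differs by a large constant factor from each of $M$, $y_\ell$, $K_\ell^2$ and $L_i$. This has three consequences:
\begin{itemize}
\item $M_i>\lambda$ if and only if $M>\lambda$ or a heavy line covers $i$. In particular, no heavy line covers a cold interval.
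\item Fast lines have $K_\ell^2>\lambda$.
\item If $i$ and $j$ are cold, then $p_i-p_j$ cannot equal $\pm k_\ell$ for a fast line $\ell$.
\end{itemize}

\emph{Step 3: Decomposition into blocks.} Cut the diagram at every cold interior interval. If one of the resulting blocks $B$ has $f_B$ fast and $s_B$ slow vertices, put $e_B=f_B/2+s_B-1$. A block contains one hot interval fewer than it has vertices, so
\[
 I-h-\tfrac12f=\sum_Be_B .
\]
Call $B$ \emph{pinned} if the interval following $B$ is cold and covered by a fast line created in $B$, or if the interval preceding $B$ is cold and covered by a fast line annihilated in $B$.

A line created in $B$ covers no interval before $B$. The forms $p_i$ of the intervals that follow pinned blocks of the first kind are therefore triangular in the momenta of the corresponding lines, so there are at most $r_\out$ such blocks. In the same way there are at most $r_\inn$ of the second kind.

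We now distribute the remaining terms of~\eqref{eq:level} as credits. Each pinned block receives $1/4$. The first block receives $b_0$, and the last one $b_N$. If there is only one block, it also receives $z$. It remains to show that $e_B$ plus the credits of $B$ is at least $f_B/16$. If $s_B\geq1$ or $f_B\geq3$, then already $e_B\geq f_B/6$. So assume $s_B=0$ and $f_B\leq2$.

\emph{Step 4: Blocks that are not the whole diagram.} Suppose first that both intervals adjacent to $B$ are cold. By~\ref{D2}, some line with a vertex in $B$ covers one of them. Every such line is fast, so $B$ is pinned. If $f_B$ were $1$, the momenta $p_i$ of the two intervals would differ by that of a single fast line, which is excluded. Hence $f_B=2$, and the total is at least $1/4$.

Otherwise $B$ is the first block and interval $0$ is hot, or the mirror image of this holds. We treat the former case. The interval $j$ following $B$ is cold. By~\ref{D1}, the lines created in $B$ that cover $j$ outnumber the incoming lines annihilated in $B$. These lines covering $j$ are fast, so $B$ is pinned. If $f_B=2$, the total is at least $1/4$. If $f_B=1$, no incoming line is annihilated in $B$. All incoming lines then cover $j$, so none is heavy and $M_0\leq\lambda$. Hence $b_0=3/8$, and the total is at least $-\frac12+\frac38+\frac14=\frac18$.

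\emph{Step 5: A single block.} Now all interior intervals are hot, there are no slow vertices, and $e_B=f/2-1$.

Take the first choice of $Z$, for which $z\geq1/4$. If $M_i>\lambda$ for all interior $i$, then $z=1$ and the total is at least $f/2$. Otherwise, some interior interval $i$ is not covered by any heavy line. By~\ref{D1}, there is a creation before $i$ whose line covers $i$, and also an annihilation after $i$ whose line covers $i$. Both vertices are fast, so $f=2$ and the total is at least $1/4$.

For the second choice the diagram is open, and
\[
 b_0+b_N+z=\tfrac12\,1(L_0>\lambda)+\tfrac12\,1(L_N>\lambda).
\]
If both $0$ and $N$ are hot, the total is at least $f/2$. If $0$ is cold, the incoming lines are fast and $B$ is pinned. The same holds for $N$ and the outgoing lines. So if exactly one of $0,N$ is cold, then $f\geq1$ and the total is at least $f/2-1/4\geq f/4$. If both are cold, then $f=2$ and the total is at least $1/4$. This proves~\eqref{eq:level}.
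\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:diagrams}]
Let $\zeta$ denote the configuration of the spectator bosons, on which the middle factors in~\eqref{eq:V} act by multiplication. It determines the values of $p$, $M$, $\cN_K$ and $W$. For fixed $\zeta$, the diagram is an integral operator from functions of the incoming momenta to functions of the outgoing momenta.

Move the weights in \ref{Pa}--\ref{Pc} onto the kernel by~\eqref{eq:pull}. This multiplies it by $Y_0^{-1}Y_N^{-1}$, and in addition by $(J_0J_N)^{-1/2}$ in case~\ref{Pa} and by a factor $\asymp W^{-2}$ in case~\ref{Pc}. Call this additional factor $\varrho$, with $\varrho=1$ in case~\ref{Pb}. By the Schur test, the part of the operator belonging to one cell has norm at most $(m_\inn m_\out)^{1/2}$ times the supremum of the integrand. By~\eqref{eq:v} and Lemma~\ref{lem:count}, this norm is
\begin{equation}\label{eq:cell}
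 \lesssim g^N\varrho Z\,\sup\Pi\ \prod_{i=1}^Nu_i\prod_{\ell\text{ not internal}}(\cN_{K_\ell}+1)^{-1/2},
\end{equation}
where
\[
 u_i=\Big(\frac{K_i^2}{x_i}\Big)^{1/2}\Big(\frac{K_i^\beta(\cN_{K_i}+1)}{y_i}\Big)^{1/2}\Big(\frac{y_i}{x_i}\Big)^{1/16}.
\]
By~\eqref{eq:W} we have $K_i^\beta(\cN_{K_i}+1)\lesssim y_i$ and $x_i\geq W^2+K_i^2$. We may thus lower the exponent of the middle factor to $1/16$. The last inequality in~\eqref{eq:W} then gives
\begin{equation}\label{eq:u}
 u_i\lesssim\min\{1,K_i/W\}\Big(\frac{W^{2-\beta}x_i^{\beta/2}}{x_i}\Big)^{1/16}=\min\{1,K_i/W\}\,(W^2/x_i)^{4\eta}.
\end{equation}
We use the four factors $(W^2/x_i)^\eta\leq1$ at each vertex for four different purposes.

\emph{The first factor controls $Z$.} We claim that $\varrho Z\sup\Pi\prod_i(W^2/x_i)^\eta\lesssim1$. In case~\ref{Pa} take $Z=(J_0J_N)^{1/2}$. In case~\ref{Pb} use $Z\leq J_*$. In case~\ref{Pc} we may assume $\theta\leq1$. With $x_*=\min_ix_i$ we have $Z\leq J_*^\theta x_*^{1-\theta}$ and $\prod_i(W^2/x_i)^\eta\leq(W^2/x_*)^{1-\theta}$, and the claim follows.

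\emph{The second factor gives the last assertion.} If $v_i$ vanishes for $|k|\leq\Lambda$, then $K_i\geq\Lambda/2$ and $(W^2/x_i)^\eta\lesssim(W/\Lambda)^{2\eta}$.

\emph{The third factor controls the sum over the $j_i$.} Let $x^*=\max_ix_i$. If $p^2$ exceeds a large multiple of $x^*$, then all $L_i\asymp p^2$. Otherwise $M\leq L_i\lesssim x^*$. For given $K_\ell,y_\ell$, the number of non-empty cells is therefore $\lesssim(1+\log(x^*/M))^{N+1}\lesssim(x^*/W^2)^\eta$.

\emph{The fourth factor controls the sums over $y_\ell$ and $K_\ell$.} With $\gamma(t)=\min\{t,t^{-\eta}\}$ we have
\[
 \min\{1,K/W\}\,(W^2/x)^\eta\leq\gamma(K/W)\,(W^2/y)^{\eta/2}.
\]
The right side is summable over dyadic $y\geq W^2$ and dyadic $K$, uniformly in $W$.

Now sum over the $j_i$, the $y_\ell$ and the scales of the internal lines. For fixed $\zeta$ and fixed scales $K_\ell$ of the other lines, the weighted operator has norm
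\[
 \lesssim g^N\prod_{\ell\text{ not internal}}\gamma(K_\ell/W)\,(\cN_{K_\ell}+1)^{-1/2}.
\]
Apply the Cauchy--Schwarz inequality in $\zeta$ and in these scales. Writing $K_\ell$ for the scale of $k_\ell$, and $m$ for the number of incoming lines, we are left to show that
\begin{equation}\label{eq:final}
 \int\ud\zeta\int_{|k_\ell|\geq K_0}\big|(a_{k_1}\cdots a_{k_m}\psi)(\zeta)\big|^2\prod_{\ell=1}^m\frac{\gamma(K_\ell/W(\zeta))}{\cN_{K_\ell}(\zeta)+1}\,\ud k_\ell\lesssim\|\psi\|^2,
\end{equation}
and the same for the outgoing lines. The left side is the integral of $|\psi(\xi)|^2$ over configurations $\xi$, weighted by a sum over all ordered choices of $m$ bosons whose removal from $\xi$ leaves $\zeta$. For every such choice, $W(\zeta)\asymp W(\xi)$ and $\cN_K(\zeta)+1\asymp\cN_K(\xi)+1$. The weight is therefore
\[
 \lesssim\Big(\sum_K\gamma\big(K/W(\xi)\big)\frac{\cN_K(\xi)}{\cN_K(\xi)+1}\Big)^m\lesssim1 .
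\]
This proves~\eqref{eq:final}, and with it \ref{Pa}--\ref{Pc}.

For~\ref{Pd}, let $(p,M)$ be arbitrary. The estimates~\eqref{eq:cell} and~\eqref{eq:u} only used the inequalities~\eqref{eq:W}, and these hold with $\cN_K=0$ and $W=1$. For a closed diagram $Y_0Y_N=Y^2$, and $m_\inn=m_\out$ is the measure of the cell. The first factor now gives $Z\sup\Pi\prod_ix_i^{-\eta}\lesssim M^{-\theta-N\eta}$, and the other three are used as before.
\end{proof}

\end{document}
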